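\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{alg}{Algorithm}
\numberwithin{equation}{section}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\diag}{\operatorname{diag}}

\title{Weighted ensembles and stationary distributions\\ in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that computes every entry of the stationary distribution of an irreducible Markov chain, with $n$ states and $m$ transitions, to relative error $\varepsilon$ in $m\,n^{o(1)}\log(1/\varepsilon)$ operations. The chain need not be reversible, and the bound does not involve the mixing time or the size of any probability. We prove the same bound for hitting probabilities and mean hitting times. The main tool is a hierarchy of coarse models built by unbiased weighted ensemble resampling.
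\end{abstract}

\section{Introduction}

The subject of this article is the cost of computing small probabilities for a finite Markov chain given by its list of transitions. Stationary probabilities, committors and reaction rates can be exponentially small in the number of states, even if all transition probabilities are of order one. A useful approximation must then have small \emph{relative} error in \emph{each} entry. We ask whether such an approximation can always be found in about the time it takes to read the input.

We show that it can. For a chain with $n$ states and $m$ transitions, relative error $\varepsilon$ in every entry is reached in
\[
m\,\exp\big(O(\sqrt{\log n}\,\log\log n)\big)\,\log(1/\varepsilon)
\]
arithmetic operations (Theorem~\ref{thm_main} and Corollary~\ref{cor}). The bit complexity is almost linear as well, for floating point input. There are three steps. We begin by using weighted particles to build sparse and unbiased models of the chain on all time scales (Sections~\ref{sec:mart}--\ref{sec:hier}). Next, we use these models to solve the problem for chains that are absorbed in moderate time (Section~\ref{sec:adapt}). Last, we reduce an arbitrary chain to this case (Section~\ref{sec:traps}).

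The classical method with entrywise accuracy is the elimination of Grassmann, Taksar and Heyman~\cite{gth,ocinneide}, which takes $O(n^3)$ operations. In exact arithmetic, Krylov methods take $O(mn)$. Directed Laplacian solvers~\cite{cohen16,cohen17,cohen18,ajss} run in nearly linear time, up to powers of the logarithms of the mixing time and of the inverse \emph{additive} error. In the present problem both logarithms can be of order $n$ or larger. Ghadiri, Nguyen and Yang~\cite{gny} studied entrywise approximation directly. For fixed point input they obtained $\tilde O(m\sqrt n)$ bit operations for symmetric diagonally dominant M-matrices, and $\tilde O(mn^{1+o(1)})$ without symmetry. Farfan, Ghadiri and Yang~\cite{fgy} then reached almost linear time in the symmetric case, using a low diameter cover for a symmetric distance between states. To our knowledge, no subquadratic bound was known for sparse nonreversible chains, and the factor $n$ in~\cite{gny} had not been removed.

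Our starting point is Aristoff's analysis~\cite{aristoff} of weighted ensemble (WE) sampling~\cite{huber}. There, the particle measure $\eta_p$ is paired with the remaining evolution to form a martingale $\eta_pK^{n-p}f$. This shows that resampling is unbiased for every $f$, under an almost arbitrary and possibly correlated selection rule, so that a coarse model is free to allocate the particles. We use this freedom to keep the weight at every state exactly fixed. Unbiasedness then plays a new role: it prevents the sampled model from containing a shortcut between states that are far apart for the true chain. A spectral approximation alone does not prevent this (Remark~\ref{rmk}). The transitions of the sampled models take the place of the cover in~\cite{fgy}.

Several other ingredients are borrowed. Finding the entries in decreasing order of size is the threshold decay method of~\cite{gny}, and predicting the next entries from a distance is the strategy of~\cite{fgy}. Sparsified powers combined with Richardson iteration come from~\cite{ps,cohen17}. Degree preserving sampling along cycles comes from~\cite{gandhi,chu}, and its use inside expanders from~\cite{appsv}. Gradual removal of damping is from~\cite{cohen16,ajss}. Our treatment of traps is in the spirit of the cycles of Freidlin and Wentzell~\cite{fw}. The constants are large, and we make no claim of practical efficiency.

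Section~\ref{sec:notation} fixes notation and lists the three results we quote. Sections~\ref{sec:mart} and~\ref{sec:bins} analyze mutation and selection, and Section~\ref{sec:hier} combines them. Sections~\ref{sec:adapt} and~\ref{sec:traps} contain the solver, and Section~\ref{sec:stat} its consequences. Rounding errors are treated in the Appendix.

\section{Notation and assumptions}\label{sec:notation}

Let $(X_p)_{p\ge0}$ be a Markov chain on $E\cup\{\partial\}$, where $E=\{1,\dots,n\}$ and the absorbing state $\partial$ can be reached from every state. The input is the list of the $m\ge n$ nonzero transition probabilities $K(u,v)$, with $u\in E$ and $v\in E\cup\{\partial\}$. We write $K$ for the $n\times n$ part, and
\[
G=(I-K)^{-1}=\sum_{p\ge0}K^p .
\]
Thus $G(u,v)$ is the mean number of visits to $v$ from $u$. For $U\subseteq E$, let $K_U$ be the restriction of $K$ to $U\times U$, and let $G_U=(I-K_U)^{-1}$. Inequalities between vectors or matrices are entrywise, and $x\approx_\varepsilon y$ means $e^{-\varepsilon}y\le x\le e^{\varepsilon}y$. Given $b\ge0$, we seek $bG$ and $Gb$ in this sense. An \emph{operation} is an addition, subtraction, multiplication, division or comparison, a memory access, or the choice of a random integer of polylogarithmic length.

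By the strong Markov property, $G(u,w)/G(w,w)$ is the probability of hitting $w$ from $u$. Counting only the visits to $v$ from that time on gives
\begin{equation}\label{eq_tri}
G(u,w)G(w,v)\le G(w,w)G(u,v).
\end{equation}

We call $K$ \emph{$Q$-bounded} if $n\le Q$ and the row sums of $G$, which are the mean absorption times, are at most $Q$. We always take $Q$ larger than a suitable absolute constant, and put
\[
k=\Big\lceil\exp\sqrt{\log Q\,\log\log Q}\Big\rceil .
\]
Thus $k$ exceeds every fixed power of $\log Q$ that occurs below. In Sections~\ref{sec:mart}--\ref{sec:adapt}, \emph{with high probability} means with failure probability at most $(nk)^{-a}$, where the constant $a$ can be chosen as large as we like. A run that exceeds its stated cost is aborted and counts as a failure.

We use the following known facts.
\begin{itemize}
\item[(F1)] If $K'(u,v)\approx_\varepsilon K(u,v)$ for all $u\in E$ and $v\in E\cup\{\partial\}$ with $v\ne u$, then $G'\approx_{2n\varepsilon}G$. Indeed, by the all minors matrix tree theorem~\cite{chaiken}, each entry of $G$ is a ratio of polynomials in these probabilities, with nonnegative coefficients and degree at most $n$.
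\item[(F2)] The average of $N$ independent, centered $n\times n$ random matrices of operator norm at most $\alpha$ has norm above $\gamma$ with probability at most $2n\exp(-N\gamma^2/8\alpha^2)$. This is the matrix Hoeffding inequality~\cite{tropp}, applied to the symmetric dilations.
\item[(F3)] The vertices of a graph with $m'$ edges can be partitioned so that at least half of the edges lie inside parts, and each part induces a graph of conductance $\phi=\Omega(1/\log^3m')$. This takes $m'\log^{O(1)}m'$ operations, and the failure probability is any fixed inverse power of $m'$~\cite{sw}. By Cheeger's inequality, in each part and for every function $f$,
\begin{equation}\label{eq_cheeger}
\min_{c\in\mathbb R}\sum_x\deg(x)(f(x)-c)^2\le2\phi^{-2}\sum_{\text{edges }xy}(f(x)-f(y))^2 .
\end{equation}
\end{itemize}

\section{Martingale framework and sampling error}\label{sec:mart}

Our coarse models have the same states as the original chain. Each consists of a transition matrix and an allocation of weight to the states.

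\begin{definition}\label{def_model}
A \emph{coarse model} is a vector $d$ of positive integers and a matrix $W$ of nonnegative integers, both indexed by $E$, such that row $u$ and column $u$ of $W$ each have sum at most $d_u$. Its transition matrix is $A=\diag(d)^{-1}W$. Its \emph{size} is $n$ plus the number of nonzero entries of $W$. We set
\[
W(u,\partial)=d_u-\sum_{v\in E}W(u,v),\qquad W(\partial,v)=d_v-\sum_{u\in E}W(u,v),\qquad W(\partial,\partial)=0,
\]
and $d_\partial=\sum_uW(u,\partial)$. The extended matrix has row and column sums exactly $d$.
\end{definition}

Let $\langle f,g\rangle=\sum_{u\in E}d_uf(u)g(u)$, and let $\|\cdot\|$ denote the associated norm and operator norm. By Cauchy--Schwarz, $\|A\|\le1$. With the convention $f(\partial)=0$, define
\begin{equation}\label{eq_dir}
\cE_A(f)=\langle f,(I-A)f\rangle=\frac12\sum_{u,v\in E\cup\{\partial\}}W(u,v)(f(u)-f(v))^2,
\qquad \mu(A)=\min_{f\ne0}\frac{\cE_A(f)}{\|f\|^2}.
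\end{equation}
The first expression defines $\cE_A$ for other matrices as well. We say $A'$ is \emph{$\gamma$-close} to $A$ if
\[
|\langle f,(A'-A)g\rangle|\le\gamma\sqrt{\cE_A(f)\cE_A(g)}\qquad\text{for all }f,g.
\]
Multiplying $d$ by a constant changes none of operator norms, $\mu$ and closeness. So we can average $N$ coarse models that share $d$, by adding their matrices $W$ and replacing $d$ with $Nd$.

Assume $\mu(A)>0$. The lazy matrix $B=(I+A)/2$ belongs to the coarse model $(2d,\diag(d)+W)$. Expanding the square gives $\|Bf\|^2\le\|f\|^2-\cE_A(f)/2$. Since $\langle f,B^kf\rangle\le(\|f\|^2+\|Bf\|^2)/2$, it follows that
\begin{equation}\label{eq_lazy}
\cE_{B^k}\ge\tfrac14\cE_A=\tfrac12\cE_B,\qquad \|B\|\le e^{-\mu(A)/4}.
\end{equation}

We estimate $B^k$ by running an ensemble for $k$ steps. The particles at a common state are split jointly, as in systematic resampling, so that each transition carries exactly its share of the weight.

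\begin{alg}[Mutation]\label{alg_mut}
Let $(d,W)$ now be the coarse model of $B$. Start with one particle of weight $d_u$ at each $u\in E\cup\{\partial\}$. Repeat the following $k$ times, at all $u\in E\cup\{\partial\}$ simultaneously.
\begin{enumerate}
\item Lay out the particles at $u$ as consecutive arcs of $\mathbb Z/d_u\mathbb Z$, with lengths equal to their weights.
\item On the same circle lay out the transitions $(u,v)$ as consecutive arcs of length $W(u,v)$, shifted by a common uniform random offset.
\item Cut the circle at the endpoints of both families. Each piece is a child of the particle that covers it. Its weight is its length, and it moves along the transition that covers it.
\end{enumerate}
For $u,v\in E$, let $W'(u,v)$ be the total weight of the final particles whose ancestral path goes from $u$ to $v$ and avoids $\partial$. Return $A'=\diag(d)^{-1}W'$.
\end{alg}

In every step, weight exactly $W(u,v)$ moves from $u$ to $v$. Hence the weight at $u$ is always $d_u$, and $(d,W')$ is a coarse model.

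\begin{theorem}\label{thm_mut}
If the model has size $s$, Algorithm~\ref{alg_mut} takes $sk^{O(1)}$ operations. Its output satisfies $\mathbb E[A']=B^k$ and is always $16k^2$-close to $B^k$.
\end{theorem}

\begin{proof}
Each step adds at most one particle per transition, which gives the cost. Let $\eta_p(u,v)$ be the weight at time $p$ of the particles that have gone from $u$ to $v$ avoiding $\partial$. Given the past, each point of the circle at $v$ is sent to $w$ with probability $W(v,w)/d_v$. So the conditional mean of $\eta_{p+1}$ is $\eta_pB$, and
\[
M_p=\eta_pB^{k-p}
\]
is a martingale, as in~\cite{aristoff}. Since $M_0=\diag(d)B^k$ and $M_k=W'$, we get $\mathbb E[A']=B^k$.

For a path $x_0,\dots,x_k$ in $E\cup\{\partial\}$, let $a(f)=\sum_{p=1}^k|f(x_p)-f(x_{p-1})|$ and
\[
\Phi=f(x_0)g(x_0)+\sum_{p=1}^kf(x_{p-1})\big(g(x_p)-g(x_{p-1})\big).
\]
Then
\[
|f(x_0)g(x_k)-\Phi|=\Big|\sum_{p=1}^k\big(f(x_0)-f(x_{p-1})\big)\big(g(x_p)-g(x_{p-1})\big)\Big|\le a(f)a(g).
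\]
If the path visits $\partial$, then also $|f(x_0)g(x_k)|\le a(f)a(g)$. Summing over the final particles, with their weights $\omega$, we find
\[
\Big|\langle f,A'g\rangle-\sum\omega\,\Phi\Big|\le2\sum\omega\,a(f)a(g).
\]
The weight crossing each transition at each step is deterministic. So $\sum\omega\,\Phi$ is deterministic, and $\sum\omega\,a(f)^2\le2k^2\cE_B(f)$ by~\eqref{eq_dir}. Thus $\langle f,A'g\rangle$ lies within $4k^2\sqrt{\cE_B(f)\cE_B(g)}$ of a constant, and within twice that distance of its mean. Now apply~\eqref{eq_lazy}.
\end{proof}

\section{Binning}\label{sec:bins}

Mutation enlarges the model. To shrink it again, we regard its transitions as particles, group them into bins, and select within each bin. The selections are correlated so that all row and column sums are conserved.

\begin{alg}[Selection]\label{alg_sel}
Let $(d,W)$ be a coarse model with $d\le Q^{O(1)}$.
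\begin{enumerate}
\item Write $W=\sum_j2^jW_j$ in binary. View $W_j$ as a bipartite graph on two copies of $E$, whose edges have weight $2^j$.
\item For each $j$, while more than $nk$ edges of $W_j$ remain, apply (F3) to them. The edges inside each part form a \emph{bin} and are removed. The edges left at the end keep their weight.
\item In each bin declare all edges live, and repeat the following until none is live. Freeze a subset of a spanning forest of the live edges, chosen so that all live degrees become even. Split the live edges into closed trails. On each trail, toss a fair coin to kill either the odd or the even numbered edges, and double the weights of the others.
\end{enumerate}
Let $W'(u,v)$ be the total surviving weight on $(u,v)$. Return $A'=\diag(d)^{-1}W'$.
\end{alg}

The subset in Step 3 is found by peeling leaves off the forest. The trails have even length because the graph is bipartite.

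\begin{theorem}\label{thm_sel}
If the model has size $s$, Algorithm~\ref{alg_sel} takes $sk^{O(1)}$ operations. With high probability the bins are such that, conditionally on them, the output is a coarse model of size at most $nk^2$, has mean $A$, and is always $k$-close to $A$.
\end{theorem}

\begin{proof}
There are $O(\log Q)$ values of $j$, and for each of them a vertex lies in $O(\log Q)$ bins. A round of Step 3 at least halves the number of live edges, and freezes fewer edges than the bin has vertices. This gives the cost and size bounds. Every coin toss preserves the mean weight of each edge and the exact weighted degree of each vertex. So the output is a coarse model with mean $A$.

Fix a bin, with initial weights $w$, final weights $w'$ and weighted degrees $\delta$. Degrees are conserved, so for any constants $c,c'$,
\begin{align*}
\Big|\sum_{u,v}(w'-w)(u,v)f(u)g(v)\Big|
&=\Big|\sum_{u,v}(w'-w)(u,v)(f(u)-c)(g(v)-c')\Big|\\
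&\le2\Big(\sum_{u\text{ left}}\delta_u(f(u)-c)^2\Big)^{1/2}\Big(\sum_{v\text{ right}}\delta_v(g(v)-c')^2\Big)^{1/2}.
\end{align*}
Regard $f$ and $g$ as functions on both copies of $E$. By~\eqref{eq_cheeger}, for the best $c,c'$ the right side is at most
\[
4\phi^{-2}\Big(\sum_{u,v}w(u,v)(f(u)-f(v))^2\Big)^{1/2}\Big(\sum_{u,v}w(u,v)(g(u)-g(v))^2\Big)^{1/2}.
\]
Sum over the bins, and use Cauchy--Schwarz and~\eqref{eq_dir}. This shows that $A'$ is $8\phi^{-2}$-close to $A$, where $8\phi^{-2}=O(\log^6Q)\le k$.
\end{proof}

\section{A hierarchy of coarse models}\label{sec:hier}

Alternating the two steps gives models on longer and longer time scales. Their transitions form a sparse directed graph that records which states are likely to lead to which.

\begin{definition}\label{def_guide}
A \emph{guide} of accuracy $\theta$ for $G$ consists of a directed graph $H$ on $E$, an integer $R$ and a matrix $Z$, such that
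\begin{itemize}
\item[(A1)] $G(u,v)\ge Q^{-R}$ for every edge $(u,v)$ of $H$;
\item[(A2)] $|G(u,v)-Z(u,v)|\le\theta$ for all $u,v$;
\item[(A3)] $Z(u,v)=0$ unless $H$ has a path from $u$ to $v$ with at most $R$ edges.
\end{itemize}
The matrix $Z$ is represented by procedures for $y\mapsto yZ$ and $y\mapsto Zy$. The \emph{cost} of the guide bounds the number of operations needed to build it and to run either procedure.
\end{definition}

\begin{theorem}\label{thm_hier}
Let $A_0$ be a coarse model of size $s$, with $d\le Q^{O(1)}$ and $\mu(A_0)\ge Q^{-O(1)}$. With high probability we can build a guide of accuracy $Q^{-21}$ for $(I-A_0)^{-1}$, with $R=k^{O(1)}$ and cost $sk^{O(1)}$.
\end{theorem}

\begin{proof}
\emph{Construction.} Given $A_i$, let $B_i=(I+A_i)/2$. Let $\bar A$ be the average of $k^5$ independent runs of Algorithm~\ref{alg_mut} on $B_i$. Let $A_{i+1}$ be the average of $k^5$ runs of Algorithm~\ref{alg_sel} on $\bar A$, with the same bins and independent coins. Write
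\[
T_i=I-B_i^k,\qquad \Delta_i=A_{i+1}-B_i^k,\qquad G_i=(I-A_i)^{-1},
\]
and let $\Sigma_i$ be the self-adjoint part of $T_i$. A matrix $A'$ is $\gamma$-close to $B_i^k$ exactly when $\|\Sigma_i^{-1/2}(A'-B_i^k)\Sigma_i^{-1/2}\|\le\gamma$. So by Theorem~\ref{thm_mut} and (F2), $\bar A$ is $\frac1{10}$-close to $B_i^k$ with high probability. In the same way, $A_{i+1}$ is $\frac1{10}$-close to $\bar A$. As $\cE_{\bar A}\le\frac{11}{10}\cE_{B_i^k}$, we obtain
\begin{equation}\label{eq_close}
\|\Sigma_i^{-1/2}\Delta_i\Sigma_i^{-1/2}\|\le\tfrac14 .
\end{equation}
Both steps are unbiased, so $\mathbb E[A_{i+1}\mid A_i]=B_i^k$. By Markov's inequality and a union bound over entries, with high probability
\begin{equation}\label{eq_dom}
A_{i+1}\le Q^{O(1)}B_i^k .
\end{equation}

By~\eqref{eq_lazy} and~\eqref{eq_close},
\[
\mu(A_{i+1})\ge\tfrac34\big(1-e^{-k\mu(A_i)/4}\big)\ge\min\{k\mu(A_i)/16,\ 1/4\}.
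\]
Hence $\mu(A_\ell)\ge1/4$ at a level $\ell=O(\log Q/\log k)$ that can be fixed in advance. We stop there. By the choice of $k$,
\begin{equation}\label{eq_k}
k^\ell=Q^{O(1)},\qquad (C\log Q)^{\ell+1}=k^{O(1)}\quad\text{for every constant }C.
\end{equation}
Each level multiplies $d$ by $2k^{10}$, so $d\le Q^{O(1)}$ throughout. Each $A_i$ with $i\ge1$ has size at most $nk^7$, so the construction costs $sk^{O(1)}$. Let $(u,v)$ be an edge of $H$ if $A_i(u,v)>0$ for some $i\le\ell$.

All constants below are uniform in $i$. We have $\|G_i\|\le1/\mu(A_i)$ and $\|\Sigma_i^{-1}\|\le4/\mu(A_i)$, and both bounds are $Q^{O(1)}$. An entry of a matrix is at most $Q^{O(1)}$ times its norm. Also, a matrix whose self-adjoint part is at least $cI$ has an inverse of norm at most $1/c$. With~\eqref{eq_close} this gives
\begin{equation}\label{eq_inv}
\|\Sigma_i^{1/2}T_i^{-1}\Sigma_i^{1/2}\|\le1,\qquad \|\Sigma_i^{1/2}G_{i+1}\Sigma_i^{1/2}\|\le\tfrac43 .
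\end{equation}

\emph{Proof of (A1).} Since $I-A_{i+1}=T_i-\Delta_i$,
\[
G_{i+1}=\sum_{j\ge0}(T_i^{-1}\Delta_i)^jT_i^{-1}.
\]
We bound the terms in two ways. By~\eqref{eq_close} and~\eqref{eq_inv}, the entries of term $j$ are at most $Q^{O(1)}4^{-j}$ in absolute value. On the other hand, $T_i^{-1}$ and $B_i^k$ are nonnegative and at most $\sum_pB_i^p=2G_i$. So $|\Delta_i|\le Q^{O(1)}G_i$ entrywise, by~\eqref{eq_dom}. Moreover $G_i^2\le Q^{O(1)}G_i$, by~\eqref{eq_tri} applied to $A_i$. Use the second bound for $j<J$ and the first for $j\ge J$. There is then a constant $C$ such that, for every $J\ge1$,
\[
G_{i+1}(u,v)\le Q^{CJ}G_i(u,v)+Q^C4^{-J}.
\]
Suppose $G_{i+1}(u,v)\ge Q^{-r}$ with $r\ge1$. Choose $J=O(r\log Q)$ so that the last term is at most $Q^{-r}/2$. Then $G_i(u,v)\ge Q^{-O(r\log Q)}$.

If $A_i(u,v)>0$, then $G_i(u,v)\ge A_i(u,v)\ge1/d_u\ge Q^{-O(1)}$. Descending through at most $\ell$ levels and using~\eqref{eq_k}, we get $G_0(u,v)\ge Q^{-k^{O(1)}}$.

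\emph{Proof of (A2) and (A3).} Fix a large constant $c$, and then $J=C'\log Q$ with $C'$ large. Define $Z_\ell=\frac12\sum_{j<J}B_\ell^j$ and, for $i<\ell$,
\[
Y_i=I-Z_{i+1}T_i,\qquad Z_i=\frac12\Big(\sum_{p<k}B_i^p\Big)\Big(\sum_{j<J}Y_i^j\Big)Z_{i+1}.
\]
We claim $\|G_i-Z_i\|\le Q^{-c}$. For $i=\ell$ this follows from~\eqref{eq_lazy}. Assume it for $i+1$. Then $Y_i=-G_{i+1}\Delta_i+(G_{i+1}-Z_{i+1})T_i$, so by~\eqref{eq_close} and~\eqref{eq_inv},
\[
\|\Sigma_i^{1/2}Y_i\Sigma_i^{-1/2}\|\le\tfrac13+Q^{O(1)-c}\le\tfrac12 .
\]
Now $(\sum_{j<J}Y_i^j)Z_{i+1}=(I-Y_i^J)T_i^{-1}$ and $G_i=\frac12(\sum_{p<k}B_i^p)T_i^{-1}$. Therefore $\|G_i-Z_i\|\le Q^{O(1)}2^{-J}\le Q^{-c}$, which proves the claim. So $Z=Z_0$ satisfies (A2).

Applying $Z_i$ to a vector, from either side, takes $R_i$ vector sums and products with the matrices $A_j$. Here $R_\ell=O(J)$ and $R_i=O(J(R_{i+1}+k))$, so $R_0=k^{O(1)}$ by~\eqref{eq_k}. This bounds the cost. It also shows that $Z$ is a linear combination of products of at most $R_0$ of the matrices $A_j$, which gives (A3).
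\end{proof}

\begin{remark}\label{rmk}
Inequality~\eqref{eq_dom} is where unbiasedness cannot be replaced by closeness. Let $A$ be simple random walk on a path, killed with probability $1/2$ at each step. Add a transition of probability $1/100$ from one end to the other. The new matrix is $\frac14$-close to $A$, yet the true Green function between the two ends is $e^{-\Omega(n)}$.
\end{remark}

To pass from $K$ to a coarse model, we allocate weight in proportion to a rough estimate of the mean number of visits.

\begin{theorem}\label{thm_guide}
If $K$ is $Q$-bounded, then with high probability we can build a guide of accuracy $Q^{-20}$ for $G$, with $R=k^{O(1)}$ and cost $mk^{O(1)}$.
\end{theorem}

\begin{proof}
Suppose first that we know a row vector $z$ with $\|z-\mathbf 1G\|_\infty\le Q^{-2}$. Then $\frac12\le z\le2Q^2$ and $z(I-K)\ge\frac12$. Put $N=Q^{25}$. By binary search, find nonnegative integers with
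\[
0\le d_u-Nz_u\le2,\qquad 0\le Nz_uK(u,v)-W(u,v)\le2 .
\]
Row $u$ of $W$ has sum at most $Nz_u$, and column $v$ has sum at most $N(z_v-\frac12)$. So this is a coarse model $A_0$ with $W(\partial,v)\ge N/2$, and~\eqref{eq_dir} gives $\mu(A_0)\ge1/(12Q^2)$. Also $0\le K-A_0\le8/N$. Hence $G_0=(I-A_0)^{-1}$ satisfies
\[
0\le G-G_0=G(K-A_0)G_0\le8Q^3/N\le Q^{-21}.
\]
The guide of Theorem~\ref{thm_hier} is therefore a guide of accuracy $Q^{-20}$ for $G$.

To find $z$, treat in turn the $Q$-bounded matrices $(1-2^{-j})K$ for $j=0,1,\dots$. Let $G^{(j)}$ be their Green functions. Then $G^{(0)}=I$, and
\[
G^{(j+1)}=\sum_{p\ge0}\big(2^{-j-1}G^{(j)}K\big)^pG^{(j)}.
\]
The row sums of $G^{(j)}$ are at most $2^j$, so the matrix in parentheses has row sum norm at most $1/2$. A guide for $G^{(j)}$ supplies a matrix $Z$ within $Q^{-19}$ of $G^{(j)}$ in that norm. Substituting $Z$ and keeping $O(\log Q)$ terms, we obtain $\mathbf 1G^{(j+1)}$ within $O(Q^{-17})$. By the first paragraph, this gives a guide for $G^{(j+1)}$. Finally $G-G^{(j)}=2^{-j}G^{(j)}KG$, so at $j=\lceil6\log_2Q\rceil$ our estimate of $\mathbf 1G^{(j)}$ can serve as $z$.
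\end{proof}

\section{Adapting to the coarse models}\label{sec:adapt}

We now compute $x=bG$ for a $Q$-bounded $K$, largest entries first. Each round solves a system with small additive error, on a set of states chosen by the guide. Properties (A2) and (A3) make this set large enough. Property (A1) keeps a state from being chosen too often.

We need the following \emph{local solver}. Given $D\subseteq E$ and a vector $\beta$ on $D$, apply Theorem~\ref{thm_guide} to $K_D$, with the same $Q$, and let $y=\beta Z$. Accept $y$ if $\|y(I-K_D)-\beta\|_\infty\le Q^{-17}\|\beta\|_\infty$, and otherwise try again. A correct guide always leads to acceptance. An accepted $y$ always satisfies
\begin{equation}\label{eq_local}
\|y-\beta G_D\|_\infty\le Q^{-15}\|\beta\|_\infty .
\end{equation}
With $O(\log Q)$ attempts the failure probability is any fixed inverse power of $Q$. The cost is $k^{O(1)}$ times the number of transitions out of states in $D$.

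\begin{alg}[A solver adapted to the guide]\label{alg_solve}
Build a guide $(H,R,Z)$ for $G$. Set $U=E$, $\beta=b$, $\cC=\emptyset$ and $\hat x=0$. While $U\ne\emptyset$ and $\tau:=\max_{v\in U}\beta_v>0$, do the following.
\begin{enumerate}
\item Add to $\cC$ every $v\in U$ with $\beta_v\ge\tau Q^{-12}$. Let $D$ be the set of states in $U$ that can be reached from $\cC$ along at most $R$ edges of $H$.
\item Apply the local solver to $D$ and the restriction $\beta_D$, obtaining $y$.
\item Let $F=\{v\in D:y_v\ge\tau/4\}$. Set $\hat x=y$ on $F$, and remove $F$ from $U$. For $w\in U$, add $\sum_{v\in F}y_vK(v,w)$ to $\beta_w$.
\end{enumerate}
Return $\hat x$.
\end{alg}

\begin{theorem}\label{thm_bounded}
Let $K$ be $Q$-bounded, let $b\ge0$, and let $0<\varepsilon\le1/2$ with $\log(1/\varepsilon)\le Q^{O(1)}$. With high probability we can compute vectors $\approx_\varepsilon bG$ and $\approx_\varepsilon Gb$ in $mk^{O(1)}\log(1/\varepsilon)$ operations.
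\end{theorem}

\begin{proof}
\emph{Accuracy of Algorithm~\ref{alg_solve}.} At the start of a round let $\xi=\beta_UG_U$. Extend $y$ and $\beta_DG_D$ by zero to $U$. The difference $\xi-\beta_DG_D$ is the contribution of the paths in $U$ that meet $U\setminus D$. Paths starting outside $\cC$ contribute at most $n\cdot\tau Q^{-12}\cdot Q$ to each entry. If $u\in\cC$ and $w\in U\setminus D$, then $G(u,w)\le Q^{-20}$ by (A2) and (A3). So the other paths contribute to entry $v$ at most
\[
\sum_{u\in\cC\cap U}\ \sum_{w\in U\setminus D}\beta_uG(u,w)G(w,v)\le\tau Q^{-17}.
\]
With~\eqref{eq_local} we get $\|y-\xi\|_\infty\le\tau Q^{-9}$. In particular $y\approx_{Q^{-8}}\xi$ on $F$. A state with $\beta_v=\tau$ has $\xi_v\ge\tau$ and so lies in $F$. Hence there are at most $n$ rounds.

Let $\tilde x$ equal $\hat x$ off $U$ and $\xi$ on $U$. Initially $\tilde x=x$, and at the end $\tilde x=\hat x$. If Step 3 used $\xi$ in place of $y$, then $\tilde x$ would not change, because $\xi=\beta_U+\xi K_U$. The new $\tilde x$ is an affine function of the values used on $F$, with nonnegative coefficients. So a round changes $\tilde x$ by a factor of at most $\exp(Q^{-8})$, and at all times
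\begin{equation}\label{eq_track}
\tilde x\approx_{Q^{-7}}x .
\end{equation}

\emph{Cost.} A state $v$ that stays in $U$ after a round with threshold $\tau$ has $\xi_v\le\tau/4+\tau Q^{-9}$. By~\eqref{eq_track}, $x_v\le\tau/3$, and the next threshold is at most $\tau/2$.

Suppose $v$ lies in $D$ in a round with threshold $\tau$. It is within $R$ edges of some $u\in\cC$. This $u$ joined $\cC$ at a threshold of at least $\tau$, so $x_u\ge\tau Q^{-13}$. By~\eqref{eq_tri} and (A1), for each edge $(w,w')$ of $H$,
\[
x_{w'}\ge x_wG(w,w')/Q\ge x_wQ^{-R-1}.
\]
Hence $x_v\ge\tau Q^{-13-R(R+1)}$. The thresholds halve, so $v$ leaves $U$ within $O(R^2\log Q)=k^{O(1)}$ rounds. All the local solves together therefore cost $mk^{O(1)}$.

The values of $\beta$ are kept in priority queues. The distances from $\cC$ in $H$, truncated at $R$, only decrease. We maintain them by rescanning the edges out of a vertex when its distance drops, which happens at most $R+1$ times. The total cost is $mk^{O(1)}$.

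\emph{Higher accuracy.} Suppose $|\hat x-x|\le\delta x$ entrywise. Since $xK\le x$, the residual $r=b-\hat x(I-K)=(x-\hat x)(I-K)$ satisfies $|r|\le2\delta x$. Run Algorithm~\ref{alg_solve} on the positive and negative parts of $r$, with the same guide, and add the difference of the results to $\hat x$. By~\eqref{eq_tri}, $xG\le nQx$. So the new error is at most
\[
2Q^{-7}|r|G\le4Q^{-5}\delta x\le\tfrac12\delta x .
\]
Thus $O(\log(1/\varepsilon))$ repetitions suffice.

For $Gb$, transpose all matrices and reverse the edges of $H$. The argument used only nonnegativity, the bound $G(u,v)\le Q$, inequality~\eqref{eq_tri} and the guides, and these all survive transposition.
\end{proof}

\section{Removing traps}\label{sec:traps}

In a general chain the absorption time can be exponentially long, because of nested traps. We remove the traps in logarithmically many rounds. In each round some states are \emph{roots}. Every root is made to jump directly out of its basin, and then a constant fraction of the roots is discarded.

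\begin{theorem}\label{thm_main}
Given any $K$ as in Section~\ref{sec:notation}, any $b\ge0$ and any $0<\varepsilon\le1/2$, we can compute vectors $\approx_\varepsilon bG$ and $\approx_\varepsilon Gb$, with probability at least $1-1/n$, in
\[
m\,\exp\big(O(\sqrt{\log n}\,\log\log n)\big)\log(1/\varepsilon)
\]
operations.
\end{theorem}

\begin{proof}
If $n$ is bounded, or if $\log(1/\varepsilon)>n^3$, use subtraction-free elimination~\cite{gth}. Otherwise put
\[
L=\lceil10\log_2n\rceil,\quad q=\lceil\log_2(n+1)\rceil,\quad \delta=\frac1{10qL},\quad Q=(5/\delta)^L,\quad \varepsilon'=\frac{\varepsilon}{6nL}.
\]
Then $\log Q=O(\log n\log\log n)$, so $k=\exp(O(\sqrt{\log n}\,\log\log n))$.

We construct chains $K_0=K,K_1,\dots,K_L$, with Green functions $G_0,\dots,G_L$, and sets of roots $E=S_0\supseteq S_1\supseteq\dots\supseteq S_L$. Write $\bar S_i=S_i\cup\{\partial\}$. Let $h_i(v,s)$ be the probability that the chain $K_i$, started at $v$, first enters $\bar S_i$ at $s$. Entrance at time zero is allowed. Let $t_i$ be the largest mean entrance time. We maintain
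\begin{equation}\label{eq_time}
1+t_i\le(5/\delta)^i ,
\end{equation}
which holds for $i=0$. By~\eqref{eq_time}, Theorem~\ref{thm_bounded} applies to the restriction of $K_i$ to $E\setminus S_i$, and to any entrywise smaller matrix. We pad such matrices with zeros to $n$ states. Round $i$ has three steps.

\emph{Step 1: basins.} Give the elements of $\bar S_i$ distinct labels of $q$ bits. For each position $j$, compute within $\delta$ the function
\[
v\mapsto\sum_{s:\text{ bit $j$ of $s$ is }1}h_i(v,s).
\]
This takes one application of Theorem~\ref{thm_bounded} per position, and the values on $\bar S_i$ are exact. For $s\in S_i$, let $V_s$ consist of the states $v\in E$ at which all $q$ estimates are within $2\delta$ of the bits of $s$. These sets are disjoint, $V_s\cap S_i=\{s\}$, and
\begin{equation}\label{eq_basin}
\{v:h_i(v,s)\ge1-\delta\}\subseteq V_s\subseteq\{v:h_i(v,s)\ge1-3q\delta\}.
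\end{equation}

\emph{Step 2: exits.} For $s\in S_i$, let $\Gamma_i(s,u)$ be the mean number of visits to $u$, starting at $s$, before leaving $V_s$. Let the other rows of $\Gamma_i$ be those of the identity. Obtain $K'$ from $K_i$ by replacing the row of each root $s$ with the exit distribution from $V_s$:
\[
K'(s,v)=\sum_{u\in V_s}\Gamma_i(s,u)K_i(u,v)\quad(v\notin V_s),\qquad K'(s,v)=0\quad(v\in V_s).
\]
The new chain is the old one observed along a subsequence of times, so it is still absorbed. Checking row by row gives $\Gamma_i(I-K_i)=I-K'$. Therefore
\begin{equation}\label{eq_factor}
G_i=(I-K')^{-1}\Gamma_i .
\end{equation}

To compute $\Gamma_i$, let $y_s=1$, and on $V_s\setminus\{s\}$ let
\[
y=K_i(s,\cdot)\big(I-(K_i)_{V_s\setminus\{s\}}\big)^{-1}.
\]
This counts the visits in one excursion from $s$ inside $V_s$. The excursion ends in an exit with probability $e_s=\sum_{u\in V_s}\sum_{v\notin V_s}y_uK_i(u,v)$, where $v=\partial$ is included. So $\Gamma_i(s,\cdot)=y/e_s$ on $V_s$. The vectors $y$ for all roots solve one block diagonal $Q$-bounded system, which we solve with accuracy $\varepsilon'$. Substituting the result in these formulas gives $\hat\Gamma_i\approx_{2\varepsilon'}\Gamma_i$, and transition probabilities $K_{i+1}\approx_{2\varepsilon'}K'$ whose rows sum to one. The matrix $\hat\Gamma_i$ has at most $2n$ nonzero entries.

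\emph{Step 3: discarding roots.} Only the rows of roots have changed. So by~\eqref{eq_basin}, under $K_{i+1}$ the next element of $\bar S_i$ visited from a root $s$ differs from $s$ with probability at least $\delta$. Mark $\partial$, and mark each root independently with probability $1/2$. For each root $s$, let $\psi(s)$ be the probability that this next element is marked. One more solve gives every $\psi(s)$ within $\delta/8$. Discard the unmarked roots whose estimate is at least $3\delta/8$, and let $S_{i+1}$ consist of the other roots.

Given that $s$ is unmarked, $\psi(s)\ge\delta/2$ with probability at least $1/2$, by the symmetry that flips the marks of the other roots. So each root is discarded with probability at least $1/4$. Hence $S_L=\emptyset$, except with probability at most $n(3/4)^L\le n^{-3}$. A discarded root has $\psi(s)\ge\delta/4$, and marked roots are kept. Thus
\[
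t_{i+1}\le t_i+(4/\delta)(1+t_i),
\]
which gives~\eqref{eq_time} for $i+1$.

\emph{The chains stay sparse.} Put $\rho=1-3q\delta$, so that $\rho^L>1/2$. We claim that if $s\in S_i$ and $K_{i+1}(s,v)>0$, then some state $u$ satisfies
\begin{equation}\label{eq_witness}
K(u,v)>0\qquad\text{and}\qquad h_i(u,s)\ge\rho^{i+1}.
\end{equation}
There is a $w\in V_s$ with $K_i(w,v)>0$, and $h_i(w,s)\ge\rho$ by~\eqref{eq_basin}. If $i=0$, take $u=w$. Otherwise let $j<i$ be the largest index with $w\in S_j$. Then $K_{j+1}(w,v)=K_i(w,v)>0$. By induction some $u$ has $K(u,v)>0$ and $h_j(u,w)\ge\rho^{j+1}$. The chains $K_i$ and $K_j$ have the same rows outside $S_j$, and $S_i\subseteq S_j$. So $h_i(u,s)\ge h_j(u,w)h_i(w,s)\ge\rho^{i+1}$, as claimed.

Since $\rho^{i+1}>1/2$, the state $u$ in~\eqref{eq_witness} determines $s$. The rows written in one round thus have at most $m$ nonzero entries in total, and every $K_i$ has at most $(L+1)m$ transitions.

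\emph{Conclusion.} Since $S_L=\emptyset$, the chain $K_L$ is $Q$-bounded by~\eqref{eq_time}. By~\eqref{eq_factor} and (F1), $G_i\approx_{(4n+2)\varepsilon'}G_{i+1}\hat\Gamma_i$. Hence
\[
G\approx_{L(4n+2)\varepsilon'}G_L\hat\Gamma_{L-1}\cdots\hat\Gamma_0 .
\]
All factors are nonnegative. We apply this product to $b$ from either side, using Theorem~\ref{thm_bounded} with accuracy $\varepsilon'$ for $G_L$. The total error is at most $\varepsilon$. We have used Theorem~\ref{thm_bounded} $O(qL)$ times, on chains with $O(Lm)$ transitions. This gives the stated cost and failure probability.
\end{proof}

\section{Stationary distributions and hitting times}\label{sec:stat}

Stationary probabilities are proportional to mean numbers of visits during a cycle. This is the identity behind the Hill relation; see the Appendix of~\cite{aristoff}.

\begin{corollary}\label{cor}
Let $P$ be an irreducible transition matrix with $n$ states and $m$ nonzero entries. With the cost and success probability of Theorem~\ref{thm_main}, we can compute each of the following with every entry correct to a factor $e^{\pm\varepsilon}$:
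\begin{enumerate}
\item the stationary distribution $\pi$;
\item the mean hitting times $\mathbb E^v[\tau_F]$ of a nonempty set $F$, for all $v\notin F$;
\item the probabilities $\mathbb P^v[\tau_{F_1}<\tau_{F_2}]$ for disjoint nonempty sets $F_1,F_2$, for all $v\notin F_1\cup F_2$.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first item, fix a state $o$, and obtain $K$ by redirecting to $\partial$ every transition into $o$. Then $G(o,v)$ is the mean number of visits to $v$ in a cycle from $o$, so $\pi(v)=G(o,v)/\sum_wG(o,w)$. Apply Theorem~\ref{thm_main} with accuracy $\varepsilon/2$.

For the other items, merge $F$, or $F_1\cup F_2$, into $\partial$. Pad the chain to $n$ states with states that are absorbed at once. The vectors sought are $G\mathbf 1$ and $Gb$, where $b_v=\sum_{w\in F_1}P(v,w)$.
\end{proof}

In the same way, Theorem~\ref{thm_main} solves entrywise any nonsingular linear system with nonpositive off-diagonal entries, nonnegative row sums and a nonnegative right side. It suffices to divide each row by its diagonal entry. Our bound exceeds the length of the input by a factor $n^{o(1)}\log(1/\varepsilon)$. We do not know whether the $n^{o(1)}$ can be made polylogarithmic.

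\section*{Appendix: Computing in finite precision}

Suppose each row of the chain is given by nonnegative weights, including the weight of $\partial$, whose normalization is the transition law. Suppose these weights and the entries of $b$ are floating point numbers with $w$-bit mantissas and exponents. Then Theorem~\ref{thm_main} and Corollary~\ref{cor} hold with
\[
m\,n^{o(1)}\big(w+\log(1/\varepsilon)\big)^{O(1)}
\]
bit operations. To see this, run the algorithm with mantissas of $p=k^{O(1)}+w+O(\log(1/\varepsilon))$ bits. There are four kinds of computation.

First, Algorithms~\ref{alg_mut} and~\ref{alg_sel} handle weights exactly, as integers of $O(\log Q)$ bits. The integers in the proof of Theorem~\ref{thm_guide} may be chosen from intervals of length $2$, so approximate data suffice to find them.

Second, applying $Z$, or the series in that proof, takes $k^{O(1)}$ steps. Each step is a vector sum or a product with a matrix whose entries lie in $[0,1]$, and so it enlarges values and errors by a factor $O(n)$ at most. The final additive error is at most $2^{-p}(2n)^{k^{O(1)}}$ times the maximum norm of the input. For $p$ as above this is below any fixed inverse power of $Q$. Only accuracy of this kind is used there.

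Third, the residual in the proof of Theorem~\ref{thm_bounded} is computed with entrywise error $O(n2^{-p})x$, because $b$, $\hat x$ and $\hat xK$ are all $O(x)$. Since $xG\le Q^2x$, this adds $2^{-p}Q^{O(1)}$ to the relative error of the next iterate.

Fourth, the remaining numerical steps compare nonnegative numbers or form their sums, products and quotients. Their relative errors are $2^{-p}n^{O(1)}$, and their effect on Green functions is controlled by (F1).

Finally, an application of Theorem~\ref{thm_bounded} multiplies the largest absolute exponent by at most $(np)^{O(1)}$, provided residual entries below $2^{-p}\hat x_v$ are set to zero. This truncation is within the error allowed above. Over $L$ rounds, exponents of $w+O(\log^2(np))$ bits therefore suffice.

\end{document}
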